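\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\into}{\hookrightarrow}
\newcommand{\iso}{\stackrel{\sim}{\ra}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\barQ}{\overline{\mathbb{Q}}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Isomorphisms of totally real pro-$p$ Galois groups}
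\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Neukirch \cite{neu} and Uchida \cite{u1} proved that every isomorphism between the absolute Galois groups of two number fields comes from an isomorphism of fields. Uchida \cite{u2} then showed that the maximal prosolvable quotients already have this property. Shimizu \cite{shim} asked whether the same is true of the maximal pro-$\cC$ quotients, for any non-trivial full class $\cC$ of finite groups. The extreme case is the class of $p$-groups. In this paper we take up this question for extensions which are totally real.

Shimizu gave a positive answer when the primes occurring in $\cC$ have non-zero upper density. Other small quotients are known to determine the field: the maximal $3$-step solvable one, by Sa\"idi and Tamagawa \cite{sata}, and the maximal pro-$\ell$-by-cyclotomic one, by Karshon and Shusterman \cite{ks}. On the other hand Koymans and Pagano \cite{kp} showed that the maximal $2$-step nilpotent quotient does not. The work closest to ours is the recent preprint \cite{cp}. It treats $p$-closed extensions in the presence of a complex prime, using the weak $p$-adic Schanuel conjecture. (It also reports that a proof of this conjecture has been announced by OpenAI.)

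If $p$ is odd and $K$ is totally real, then no complex prime ever appears in the maximal pro-$p$ extension of $K$. Leopoldt's conjecture predicts that each finite layer has only one $\Z_p$-extension, so that the free parts of the abelianizations of the open subgroups record nothing but the cyclotomic character. The same holds for $p=2$ if one keeps to totally real $2$-extensions. We know of no earlier case in which such a pro-$p$ group has been shown to determine its field. We will prove that every isomorphism comes from an isomorphism of fields for each of the following extensions of a totally real number field $K$.
\begin{enumerate}
\item The maximal totally real pro-$2$ extension, for any $K$.
\item The maximal pro-$p$ extension with $p$ odd, provided that one $p$-adic completion of $K$ contains a primitive $p^{th}$ root of unity.
\item The maximal pro-$\{p,\ell\}$ extension, for any $K$ and any odd primes with $\ell \mid p-1$.
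\end{enumerate}
We use neither Leopoldt's conjecture nor any form of Schanuel's conjecture.

The argument runs as follows. Write the $p$-adic cyclotomic character as $\omega\psi$, with $\omega$ the Teichm\"uller character. Then $\psi$ is a character of our pro-$p$ group, and any isomorphism $\phi$ respects it. If $\eta$ is a character of order dividing $p$, cohomology classes with coefficients in $\psi\eta$ are Kummer classes in an odd eigenspace for a CM field. Units do not contribute to such an eigenspace. So, for suitable $\eta$, there is just one class $\kappa_\eta$ which is ramified in a prescribed way at a fixed auxiliary prime, and at no other prime away from $p$. The isomorphism $\phi$ matches these classes up to a scalar, and a key point is that this scalar does not depend on $\eta$.

Suppose now that $\phi$ also matches two $p$-adic decomposition groups. It then induces a linear map between spaces of $p$-adic logarithms, about which we know nothing. However we can vary $\eta$ without changing it at $p$. In this way we obtain infinitely many linear relations between logarithms of algebraic numbers, all with the same coefficients. A theorem of Waldschmidt and Masser shows that, up to a finite dimensional error, these relations hold between the algebraic numbers themselves. Looking at the Galois action on those numbers produces the isomorphism of fields.

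Our treatment of decomposition groups follows Neukirch's method \cite{neu}. The idea of using transcendence to show that a $p$-adic linear map is algebraic goes back to Serre \cite{serre}, and was combined with Waldschmidt's theorem by Henniart \cite{hen}. The use of auxiliary elementary abelian extensions to single out an isomorphism of fields goes back to Uchida \cite{u1}.

We do not answer Shimizu's question completely. If $p$ is odd and no $p$-adic completion of $K$ contains the $p^{th}$ roots of unity (for instance if $K=\Q$), then the $p$-adic decomposition groups in the pro-$p$ Galois group are free, and we do not know how to recognize them. In this case we prove only that $\phi$ comes from an isomorphism of fields as soon as it keeps a single suitable element inside a $p$-adic decomposition group.

Section 2 contains precise statements. Section 3 collects what we need about characters, local Galois groups and logarithms. Section 4 concerns decomposition groups and section 5 the classes $\kappa_\eta$. In section 6 we construct the isomorphism of fields, and in section 7 we deduce the theorems.

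\section{Summary of results}

\subsection{Pro-$p$ extensions}

Let $p$ be any prime. For a number field $K$ we will write $K(p)$ for the maximal pro-$p$ extension of $K$ in which all real places stay real, and we set
\[ \Gamma_K=\Gal(K(p)/K). \]
The condition at the real places is automatic for odd $p$, in which case $\Gamma_K$ is the maximal pro-$p$ quotient of the absolute Galois group of $K$.

If $\Omega/K$ and $\Omega'/L$ are Galois extensions, we will say that an isomorphism $\phi:\Gal(\Omega/K) \iso \Gal(\Omega'/L)$ is {\em induced} by an isomorphism of fields $s:\Omega \iso \Omega'$ if $\phi(g)=sgs^{-1}$ for all $g$. This implies that $sK=L$.

\begin{thm}\label{thma} Suppose that $K$ is a totally real number field and that some $p$-adic completion of $K$ contains a primitive $p^{th}$ root of unity. (This is no condition if $p=2$.) Let $L$ be any number field. Then every isomorphism $\Gamma_K \iso \Gamma_L$ is induced by a unique isomorphism $K(p) \iso L(p)$. \end{thm}

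Thus $\Gamma_K$ determines $K$ among all number fields, and $\Out(\Gamma_K)=\Aut(K)$. For every $p$ there are infinitely many fields satisfying the hypothesis. For instance if $p=3$ one may take $K=\Q(\sqrt{d})$ for any positive $d \equiv 6 \bmod 9$.

Without the local hypothesis we have the following criterion.

\begin{thm}\label{thmb} Suppose that $K$ is a totally real number field, that $L$ is a number field and that $\phi:\Gamma_K \iso \Gamma_L$. Then the following are equivalent.
\begin{enumerate}
\item $\phi$ is induced by a unique isomorphism $K(p) \iso L(p)$.
\item There is an element $\gamma \neq 1$ of $\Gamma_K$, acting trivially on the cyclotomic $\Z_p$-extension of $K$, such that both $\gamma$ and $\phi(\gamma)$ lie in decomposition groups of $p$-adic places.
\end{enumerate}
\end{thm}

\subsection{Larger extensions}

We will call a totally real algebraic extension of $\Q$ {\em $p$-saturated} if it has no totally real cyclic extension of degree $p$.

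\begin{thm}\label{thmc} Let $p$ and $\ell$ be primes, possibly equal. Suppose that $\Omega/K$ and $\Omega'/L$ are Galois extensions of number fields, and that $\Omega$ and $\Omega'$ are totally real, $p$-saturated and $\ell$-saturated. Suppose also that, for some $p$-adic place $\gp$ of $\Omega$, the field $\Omega_\gp$ contains a primitive $\ell^{th}$ root of unity. Then every isomorphism $\Gal(\Omega/K) \iso \Gal(\Omega'/L)$ is induced by a unique isomorphism $\Omega \iso \Omega'$. \end{thm}

If $\Sigma$ is a set of primes, write $K^\Sigma$ for the maximal pro-$\Sigma$ extension of $K$.

\begin{cor}\label{cord} Let $\Sigma$ be a set of odd primes. Suppose that it contains primes $p \neq \ell$ such that every prime factor of the order of $p$ in $\F_\ell^\times$ lies in $\Sigma$. If $K$ is a totally real number field and $L$ is any number field, then every isomorphism $\Gal(K^\Sigma/K) \iso \Gal(L^\Sigma/L)$ is induced by a unique isomorphism $K^\Sigma \iso L^\Sigma$. \end{cor}

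For example every totally real number field is determined by its maximal pro-$\{3,7\}$ Galois group.

\section{Algebraic background}

\subsection{Notations}

{\em All number fields will be subfields of a fixed algebraic closure $\barQ$ of $\Q$. Homomorphisms and cochains on profinite groups will be continuous, and subgroups will be closed.}

We will write $G_K$ for the absolute Galois group of a field $K$. If $v$ is a place of an infinite algebraic extension $\Omega$ of $\Q$, then $\Omega_v$ will denote the union of the completions at $v$ of the number fields in $\Omega$.

The field $K(p)$ has no cyclic extension of degree $p$ in which all real places stay real, because the Galois closure over $K$ of such an extension would be contained in $K(p)$. Hence $E(p)=K(p)$ for any finite subextension $E$ of $K(p)/K$, and the groups $\Gamma_E$ are exactly the open subgroups of $\Gamma_K$. If $v$ is a finite place of $K(p)$ we will write $D_v \supset I_v$ for its decomposition and inertia groups in $\Gamma_K$.

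We factor the $p$-adic cyclotomic character as $\chi=\omega\psi$, where $\omega$ has finite order and $\psi$ is valued in $1+2p\Z_p$. The character $\psi$ cuts out the cyclotomic $\Z_p$-extension, and so factors through $\Gamma_K$. The character $\omega$ cuts out $K(\zeta_{2p})$, and sends every complex conjugation to $-1$.

\subsection{Characters of order $p$}

Let $\mu_p$ denote the group of $p^{th}$ roots of unity in $\barQ_p$, always with the trivial Galois action, and set
\[ X_K=\Hom(\Gamma_K,\mu_p). \]
We will also think of the elements of $X_K$ as characters of $G_K$. An embedding of number fields $s:K \into N$ gives a homomorphism
\[ s_*:X_K \lra X_N, \qquad (s_*\eta)(g)=\eta(\sigma^{-1}g\sigma), \]
where $\sigma \in G_\Q$ is any extension of $s$. It does not depend on $\sigma$, and $(st)_*=s_*t_*$. If $\phi:\Gamma_K \iso \Gamma_L$ we will similarly write $\phi_*\eta=\eta \circ \phi^{-1}$.

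\begin{lem}\label{gw} Let $K$ be a number field.
\begin{enumerate}
\item\label{gw1} If $S$ is a finite set of finite places of $K$, then the restriction map $X_K \ra \prod_{v \in S} \Hom(G_{K_v},\mu_p)$ is surjective. In particular $X_K$ is infinite.
\item\label{gw2} If $v$ is a finite place of $K(p)$, then $D_v$ is the maximal pro-$p$ quotient of $G_{K_v}$.
\item\label{gw3} For any embedding of number fields $s:K \into N$, the kernel of $s_*$ is finite.
\item\label{gw4} If $s,t:K \into N$ are embeddings such that $s_*$ and $t_*$ agree on a subgroup of finite index in $X_K$, then $s=t$.
\end{enumerate}
\end{lem}

\begin{proof} The first part is the Grunwald--Wang theorem for the exponent $p$, where the special case does not arise, with the trivial character prescribed at the real places. (See section IX.2 of \cite{nsw}.) Applying it to all finite subextensions of $K(p)/K$, we see that $K(p)_v$ has no cyclic extension of degree $p$. This gives the second part. The third part holds because $N/sK$ has only finitely many intermediate fields.

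For the fourth part we may enlarge $N$ to be Galois over $\Q$. Suppose that $s \neq t$. Choose $n$ rational primes which split completely in $N$, places $w_1,\dots,w_n$ of $N$ above them, and Frobenius lifts $f_1,\dots,f_n \in G_N$ at these places. The $2n$ places $s^{-1}w_i$ and $t^{-1}w_i$ of $K$ are distinct. By the first part we can find $\eta \in X_K$ which is trivial at each $t^{-1}w_i$, and is any given unramified character at each $s^{-1}w_i$. Hence
\[ \eta \longmapsto \big( (s_*\eta/t_*\eta)(f_i) \big)_i \]
maps $X_K$ onto $\mu_p^n$. So the subgroup on which $s_*$ and $t_*$ agree has index at least $p^n$ for every $n$, a contradiction. \end{proof}

\subsection{Local Galois groups}\label{local}

We will call a finite place $v$ of $K(p)$, or of $K$, {\em visible} if $K_v$ contains a primitive $p^{th}$ root of unity. For places of $K(p)$ this notion does not change if we replace $K$ by a finite extension inside $K(p)$. By part \ref{gw2} of lemma \ref{gw}, the group $D_v$ is finitely generated and has the following structure. (See section VII.5 of \cite{nsw}.)
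\begin{itemize}
\item If $v$ is not visible then $D_v$ is a free pro-$p$ group. If moreover $v \nmid p$, then $D_v \cong \Z_p$ and $I_v$ is trivial.
\item If $v$ is visible then $H^2(D_v,\F_p) \neq (0)$, while $H^2(H,\F_p)=(0)$ for every subgroup $H$ of infinite index. (The second assertion holds because restriction multiplies the invariant of a local Brauer class by the degree.)
\item If $v$ is visible and $v \nmid p$, then $I_v \cong \Z_p$ and $D_v$ acts on it by $\chi$. Moreover $I_v$ is the preimage of the torsion subgroup of $D_v^{\rm ab}$.
\item The $\Z_p$-rank of $D_v^{\rm ab}$ is $1$ if $v \nmid p$, and is $1+[K_v:\Q_p]$ if $v \mid p$.
\end{itemize}

\subsection{Logarithms}

Fix an embedding $\iota:\barQ \into \barQ_p$. Let $A$ denote the tensor product with $\Q$ of the multiplicative group of algebraic numbers which are units at all places above $p$. We will write $A$ additively. It has an action of $G_\Q$. The map $x \mapsto \log_p(\iota x)$ is injective on $A$, and we will denote its image by $\cL$. We extend it to a $\barQ_p$-linear map
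\[ \log: A \otimes_\Q \barQ_p \lra \barQ_p. \]
The group $G_\Q$ will act on $A \otimes_\Q \barQ_p$ through the first factor only.

We will use the $p$-adic case of the following theorem of Waldschmidt and Masser. (See \cite{wald}, and \cite{das} for an exposition of this form of it.)

\begin{thm}\label{wm} Let $M$ be an $m \times n$ matrix with entries in $\cL$, whose rank over $\barQ_p$ is less than $mn/(m+n)$. Then there are $P \in \GL_m(\Q)$ and $Q \in \GL_n(\Q)$ such that $PMQ$ contains an $m' \times n'$ block of zeros with $m'/m+n'/n>1$. \end{thm}

The next corollary is a well known consequence, but we include its short deduction.

\begin{cor}\label{fin} If $W \subset \barQ_p$ is a finite dimensional $\Q$-subspace, then the kernel of $\log:A \otimes_\Q W \ra \barQ_p$ is finite dimensional over $\Q$. In particular there is a number field $N$ such that $G_N$ fixes this kernel pointwise. \end{cor}

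\begin{proof} A basis $e_1,\dots,e_m$ of $W$ identifies the kernel with
\[ Y=\{ y \in \cL^m:\,\, e_1y_1+\dots+e_my_m=0\}. \]
We will show by induction that $\dim_\Q Y$ is bounded in terms of $m$ alone. If $m=1$ then $Y=(0)$. In general suppose that $Y$ contains $n>m(m-1)$ vectors which are linearly independent over $\Q$, and let $M$ be the matrix with these columns. Its rank is at most $m-1<mn/(m+n)$, so theorem \ref{wm} applies.

We have $m' \geq 1$. No column of $PMQ$ vanishes, so $m' \leq m-1$ and hence $n'>n/m$. Thus more than $n/m$ independent elements of $Y$ lie in $U \otimes_\Q \cL$, for some proper subspace $U \subset \Q^m$. The form $\sum e_iy_i$ is injective on $U$, so its coefficients with respect to a basis of $U$ are again linearly independent over $\Q$. The inductive hypothesis now bounds $n/m$. \end{proof}

\section{Generalities on decomposition groups}

{\em In this section $K$ and $L$ are arbitrary number fields.} The arguments are Neukirch's, adapted to the groups $\Gamma_K$. (Compare chapter XII of \cite{nsw}.)

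\begin{lem}\label{dec}
\begin{enumerate}
\item\label{dec0} If $1 \neq \gamma \in \Gamma_K$, then for every sufficiently small open subgroup $\Gamma_E$ containing $\gamma$ there is an $\eta \in X_E$ with $\eta(\gamma) \neq 1$.
\item\label{dec1} If $v \neq w$ are finite places of $K(p)$, then $D_v \cap D_w=\{1\}$.
\item\label{dec2} A non-zero class in $H^2(\Gamma_K,\F_p)$ has non-zero restriction to $D_v$ for some finite place $v$. The places with this property lie above finitely many places of $K$.
\item\label{dec3} If $H \subset \Gamma_K$ is a subgroup with $H^2(H,\F_p) \neq (0)$, then $H^2(H \cap D_v,\F_p) \neq (0)$ for some visible place $v$.
\end{enumerate}
\end{lem}

\begin{proof} The subgroup generated by $\gamma$ has a character of order $p$, and it is the intersection of the open subgroups which contain it. So this character extends to one of them. The first part follows.

For the second part suppose that $1 \neq \gamma \in D_v \cap D_w$. The closed set $\{g \in \Gamma_K:\, gv=w\}$ does not meet the subgroup generated by $\gamma$. So we may choose $E$ and $\eta$ as in the first part such that $v$ and $w$ are distinct on $E$. By lemma \ref{gw} some element of $X_E$ agrees with $\eta$ on $D_v \cap \Gamma_E$ and is trivial on $D_w \cap \Gamma_E$. Evaluating it at $\gamma$ gives a contradiction.

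For the third part let $\widetilde{\Gamma}$ be a central extension of $\Gamma_K$ by $\F_p$ which splits over every $D_v$. Complex conjugations have trivial image in $\Gamma_K$, so the corresponding class in $H^2(G_K,\F_p)$ is locally trivial at all places. It therefore vanishes, as one sees by restricting to $K(\zeta_p)$ and using the Hasse principle for the Brauer group. Thus $G_K \ra \Gamma_K$ lifts to a homomorphism $\rho:G_K \ra \widetilde{\Gamma}$, which sends each complex conjugation into $\F_p$. If $p$ is odd then $\rho$ kills them. If $p=2$ we can arrange this by multiplying $\rho$ by the character of $K(\sqrt{a})/K$, for some $a \in K^\times$ with suitable signs. Then $\rho$ factors through $\Gamma_K$ and splits the extension. For the finiteness, note that any class is inflated from a finite quotient. If $v$ is unramified in this quotient, then the restriction of the class to $D_v$ is inflated from $D_v/I_v \cong \Z_p$, and so is zero.

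For the fourth part extend a non-zero class $c \in H^2(H,\F_p)$ to an open subgroup $\Gamma_{E_0} \supset H$. For each open subgroup $\Gamma_E$ between $H$ and $\Gamma_{E_0}$, let $S_E$ be the set of finite places of $E$ at which $c$ is locally non-zero. By the third part the $S_E$ form an inverse system of non-empty finite sets. Hence there is a place $v$ of $K(p)$ such that $c$ is non-zero on $\Gamma_E \cap D_v$ for all these $E$. It follows that $c$ is non-zero on $H \cap D_v$. Subgroups of free pro-$p$ groups are free, so $v$ is visible. \end{proof}

\begin{lem}\label{corr} Suppose that $\phi:\Gamma_K \iso \Gamma_L$.
\begin{enumerate}
\item There is a unique bijection $v \mapsto \phi(v)$ from the visible places of $K(p)$ to those of $L(p)$ with $\phi(D_v)=D_{\phi(v)}$. It satisfies $\phi(gv)=\phi(g)\phi(v)$ for $g \in \Gamma_K$.
\item A visible place $v$ is $p$-adic if and only if $\phi(v)$ is. If it is not, then $\phi(I_v)=I_{\phi(v)}$, and $\chi \circ \phi=\chi$ on $D_v$.
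\item $\psi \circ \phi=\psi$ on $\Gamma_K$.
\end{enumerate}
\end{lem}

\begin{proof} Let $v$ be visible and set $H=\phi(D_v)$. By lemma \ref{dec} there is a visible place $w$ of $L(p)$ with $H^2(H \cap D_w,\F_p) \neq (0)$. Then $H \cap D_w$ is open in $H$, and so contains an open normal subgroup $H_0$ of $H$. For $h \in H$ we have $\{1\} \neq H_0 \subset D_w \cap D_{hw}$, so that $hw=w$. Thus $\phi(D_v) \subset D_w$. In the same way $\phi^{-1}(D_w) \subset D_{v'}$ for some $v'$, and $D_v \subset D_{v'}$ forces $v'=v$. So $\phi(D_v)=D_w$. The rest of the first part holds because a place is determined by its decomposition group.

The second part follows from the descriptions in section \ref{local}.

For the third part it now suffices to show that $\Gamma_K$ is generated by the $D_v$ with $v$ visible and $v \nmid p$. If not, some $\eta \neq 1$ in $X_K$ is trivial on all of them. Then almost all places which split completely in $K(\zeta_p)$ also split in the degree $p$ extension cut out by $\eta$. By the Chebotarev density theorem this extension is contained in $K(\zeta_p)$, which is absurd. \end{proof}

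\section{Kummer classes}

Set $R=\Q_p(\mu_p) \subset \barQ_p$, and fix a basis of $\Z_p(1)$. Let $K$ be a number field. To $\eta \in X_K$ we attach:
\begin{itemize}
\item the one dimensional representation $V_\eta=R(\psi\eta)$ of $\Gamma_K$;
\item the finite abelian extension $F_\eta/K$ cut out by $\omega$ and $\eta$;
\item the character $\theta_\eta=\omega\eta^{-1}$ of $\Gal(F_\eta/K)$. It sends the complex conjugation at any real place of $K$ to $-1$.
\end{itemize}
We will call $\eta$ {\em admissible} if $\theta_\eta$ is non-trivial on $G_{K_u}$ for every place $u \mid p$ of $K$. This condition is automatic at a place $u$ which is not visible, since there $\omega$ is non-trivial and has order prime to $p$.

The field $K(p)$ has no $\Z_p$-extension, because real places stay real in a $\Z_p$-extension. So inflation identifies $H^1(\Gamma_K,V_\eta)$ with $H^1(G_K,V_\eta)$. We have $V_\eta=R(1) \otimes \theta_\eta^{-1}$. Hence restriction to $F_\eta$ and Kummer theory give
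\begin{equation}\label{kum} H^1(\Gamma_K,V_\eta)=(\widehat{F_\eta^\times} \otimes_{\Z_p} R)^{\theta_\eta}. \end{equation}
Here the hat denotes $p$-adic completion and the superscript denotes an eigenspace. We will treat (\ref{kum}) as an identification.

\subsection{The local case}

\begin{lem}\label{loclem} Suppose that $\eta_0 \in X_K$ is admissible, that $\gp$ is a $p$-adic place of $K(p)$, and that $\lambda:H^1(D_\gp,V_{\eta_0}) \ra R$ is $R$-linear. Set $n=[K_\gp:\Q_p]$.
\begin{enumerate}
\item $H^1(D_\gp,V_{\eta_0})$ has dimension $n$.
\item There are $\sigma_1,\dots,\sigma_n \in G_\Q$ with distinct restrictions to $K$, and $c_1,\dots,c_n \in \barQ_p$, with the following property. If $\eta \in X_K$ agrees with $\eta_0$ on $D_\gp$, and if $x \in (F_\eta^\times \otimes R)^{\theta_\eta}$ lies in $A \otimes_\Q R$, then
\[ \lambda(x|_{D_\gp})=\log \Big( \sum_{j=1}^n c_j \sigma_j x \Big). \]
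If $\lambda \neq 0$ then the $c_j$ may be taken not all zero.
\end{enumerate}
\end{lem}

\begin{proof} Choose an embedding $\iota_0:\barQ \into \barQ_p$ inducing $\gp$, and use it to regard $K_\gp$ as a subfield of $\barQ_p$. The closure $M$ of $\iota_0F_\eta$, and the restriction $\theta$ of $\theta_\eta$ to $\Gal(M/K_\gp)$, are the same for all $\eta$ under consideration. As in (\ref{kum}) we have
\[ H^1(D_\gp,V_{\eta_0})=(\widehat{M^\times} \otimes_{\Z_p} R)^\theta, \]
and $x|_{D_\gp}$ corresponds to $\iota_0x$. Since $\theta \neq 1$ this eigenspace comes from the units of $M$, and $\log_p$ identifies it with $(M \otimes_{\Q_p} R)^\theta$. The first part follows from the normal basis theorem.

Each $\Q_p$-embedding $\tau:M \into \barQ_p$ extends to an $R$-linear map $M \otimes_{\Q_p} R \ra \barQ_p$, and these span all such maps over $\barQ_p$. Two embeddings which agree on $K_\gp$ give proportional maps on the $\theta$-eigenspace. So if $\tau_1,\dots,\tau_n \in G_{\Q_p}$ extend the $n$ embeddings of $K_\gp$, then
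\[ \lambda=\sum_j c_j\, \tau_j \circ \log_p \]
for some $c_j \in \barQ_p$, which are not all zero if $\lambda \neq 0$. The $\tau_j$ commute with $\log_p$. Thus it suffices to define $\sigma_j$ by $\tau_j\iota_0=\iota\sigma_j$. \end{proof}

\subsection{The global case}

Let $S$ be a finite set of finite places of $K$, none above $p$. We will write $H_S(K,\eta)$ for the space of classes in $H^1(\Gamma_K,V_\eta)$ which restrict to zero on $I_u$ for every finite place $u$ of $K(p)$ lying above neither $p$ nor $S$. Let $r_2(K)$ denote the number of complex places of $K$.

\begin{lem}\label{dim} If $\eta$ is admissible, then $H_S(K,\eta)=(\cO_{F_\eta,S}^\times \otimes R)^{\theta_\eta}$. This space has dimension
\[ r_2(K)+\#\{ v \in S:\,\, \theta_\eta|_{G_{K_v}}=1\}. \]
\end{lem}

\begin{proof} Write $F=F_\eta$ and $\Delta=\Gal(F/K)$. With coefficients in $V_\eta$, both inflation and restriction to an open subgroup are injective on $H^1$. So we may test the defining conditions on the inertia subgroups of $G_F$. At a place not above $p$, the restriction to inertia of the Kummer class of $x$ is the valuation of $x$ times the tame character. Thus the conditions say that $x$ has valuation zero outside $S$ and $p$. The valuations above $p$ vanish on the whole $\theta_\eta$-eigenspace, because $\eta$ is admissible. As the class group of $F$ is finite, the elements of $\widehat{F^\times}$ with valuation zero outside $S$ form the group $\cO_{F,S}^\times \otimes \Z_p$. This proves the first assertion.

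By the equivariant form of Dirichlet's unit theorem,
\[ (\cO_{F,S}^\times \otimes R) \oplus R \cong \bigoplus_{v \in S \,\,{\rm or}\,\, v \mid \infty} \Ind_{\Delta_v}^\Delta R. \]
The character $\theta_\eta$ is non-trivial, and it occurs in the summand indexed by $v$ exactly when it is trivial on $\Delta_v$. This never happens for real $v$ and always happens for complex $v$. \end{proof}

Now suppose that $\phi:\Gamma_K \iso \Gamma_L$. By lemma \ref{corr}, pulling back along $\phi$ gives isomorphisms
\[ \phi^*:H^1(\Gamma_L,V_{\phi_*\eta}) \iso H^1(\Gamma_K,V_\eta). \]
Away from $p$ only visible places have non-trivial inertia groups. So if $S$ consists of visible places, the same lemma shows that
\begin{equation}\label{sel} \phi^* H_{\phi(S)}(L,\phi_*\eta)=H_S(K,\eta). \end{equation}

\begin{lem}\label{adm} Suppose that $\phi:\Gamma_K \iso \Gamma_L$.
\begin{enumerate}
\item There is an $\eta_0 \in X_K$ such that both $\eta_0$ and $\phi_*\eta_0$ are admissible.
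\item $r_2(K)=r_2(L)$. In particular if $K$ is totally real then so is $L$.
\end{enumerate}
\end{lem}

\begin{proof} Choose one place $u$ of $K(p)$ above each visible $p$-adic place of $K$. The places $\phi(u)$ then lie above all the visible $p$-adic places of $L$. For each $u$, the two admissibility conditions exclude at most two values of $\eta_0|_{D_u}$, while $\Hom(D_u,\mu_p)$ has at least $p^2$ elements. So the first part follows from lemma \ref{gw}. The second follows from lemma \ref{dim} and (\ref{sel}), applied to $\eta_0$ with $S$ empty. \end{proof}

\section{Recovering the field}

\subsection{A single layer}

Suppose that $\phi:\Gamma_K \iso \Gamma_L$. We will say that an isomorphism $s:K \iso L$ is {\em adapted} to $\phi$ if $s_*$ and $\phi_*$ agree on a subgroup of finite index in $X_K$. By part \ref{gw4} of lemma \ref{gw} there is at most one such $s$.

\begin{lem}\label{key} Suppose that $K$ and $L$ are totally real and that $\phi:\Gamma_K \iso \Gamma_L$. Suppose also that we are given
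\begin{itemize}
\item $p$-adic places $\gp$ of $K(p)$ and $\gq$ of $L(p)$;
\item a subgroup $B \subset D_\gp \cap \phi^{-1}(D_\gq)$;
\item and $\eta_0 \in X_K$ with both $\eta_0$ and $\phi_*\eta_0$ admissible;
\end{itemize}
such that the restriction map $H^1(D_\gp,V_{\eta_0}) \ra H^1(B,V_{\eta_0})$ is not zero. Then there is an isomorphism $K \iso L$ adapted to $\phi$. \end{lem}

\begin{proof} We will write $\eta'$ for $\phi_*\eta$.

We first set up a family of characters. Choose a finite place $v \nmid p$ of $K(p)$ such that $v|_K$ splits completely in $F_{\eta_0}$. It is visible, and we set $w=\phi(v)$. We have $\chi(D_w)=\chi(D_v) \subset 1+2p\Z_p$, so $\omega$ is trivial on $G_{L_w}$. Let $X^0$ be the group of $\eta \in X_K$ such that $\eta$ is trivial on $D_v$, and such that $\eta$ and $\eta'$ are trivial on all the $p$-adic decomposition groups of $\Gamma_K$ and $\Gamma_L$ respectively. These conditions concern finitely many conjugacy classes of finitely generated subgroups, so $X^0$ has finite index in $X_K$. For every $\eta \in \eta_0X^0$:
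\begin{itemize}
\item $\eta$ and $\eta'$ are admissible;
\item $\eta=\eta_0$ on $D_\gp$, and $\eta'=\eta_0'$ on $D_\gq$;
\item $v|_K$ splits completely in $F_\eta$, and $w|_L$ splits completely in $F_{\eta'}$.
\end{itemize}

Next we construct the classes. Fix a place $\overline{v}$ of $\barQ$ above $v$. For $\eta \in \eta_0X^0$ choose $\alpha_\eta \in F_\eta^\times \otimes \Q$ whose divisor is the prime of $F_\eta$ below $\overline{v}$. Then $\alpha_\eta \in A$, and we set
\[ \kappa_\eta=\sum_{\delta \in \Gal(F_\eta/K)} \delta\alpha_\eta \otimes \theta_\eta(\delta)^{-1} \in A \otimes_\Q R_0, \]
where $R_0 \subset R$ is the finite extension of $\Q$ generated by the roots of unity of order dividing $p(p-1)$. This element lies in the $\theta_\eta$-eigenspace and has valuation $1$ at $\overline{v}$. By lemma \ref{dim} it spans $H_{\{v|_K\}}(K,\eta)$. Its restriction to $I_v$ is the tame character $t_v:I_v \iso \Z_p$, which does not depend on $\eta$. In the same way, using $L$, $w$ and $\eta'$, we obtain $\kappa'_\eta \in A \otimes_\Q R_0$, which spans $H_{\{w|_L\}}(L,\eta')$ and restricts to $t_w:I_w \iso \Z_p$.

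Define $b \in \Z_p^\times$ by $t_w \circ \phi=bt_v$. By (\ref{sel}) the class $\phi^*\kappa'_\eta$ is a multiple of $\kappa_\eta$. Restricting to $I_v$, we find that
\begin{equation}\label{scal} \phi^*\kappa'_\eta=b\kappa_\eta \qquad {\rm for\ all\ } \eta \in \eta_0X^0. \end{equation}

We now pass to logarithms. Choose a linear form on $H^1(B,V_{\eta_0})$ which does not vanish on the image of $H^1(D_\gp,V_{\eta_0})$. Composing it with restriction to $B$, and with pull back along $\phi:B \ra D_\gq$, we get linear forms $\lambda \neq 0$ on $H^1(D_\gp,V_{\eta_0})$ and $\lambda'$ on $H^1(D_\gq,V_{\eta_0'})$. By (\ref{scal}) we have
\[ b\lambda(\kappa_\eta|_{D_\gp})=\lambda'(\kappa'_\eta|_{D_\gq}). \]
Apply lemma \ref{loclem} to $b\lambda$ and to $\lambda'$. We obtain $\sigma_j,\sigma'_k \in G_\Q$ and $c_j,c'_k \in \barQ_p$, all independent of $\eta$, such that
\[ z_\eta=\sum_j c_j\sigma_j\kappa_\eta-\sum_k c'_k\sigma'_k\kappa'_\eta \]
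satisfies $\log z_\eta=0$ for every $\eta \in \eta_0X^0$. The embeddings $s_j=\sigma_j|_K$ are distinct, and we may suppose that $c_1 \neq 0$. Set $s'_k=\sigma'_k|_L$.

All the $z_\eta$ lie in $A \otimes_\Q W$, where $W=\sum_j c_jR_0+\sum_k c'_kR_0$ is finite dimensional over $\Q$. By corollary \ref{fin} there is a single number field $N$ such that $G_N$ fixes every $z_\eta$. We may suppose that $N$ is Galois over $\Q$ and contains $K$, $L$ and $\zeta_{2p}$. For $g \in G_N$ we then have
\[ g\sigma_j\kappa_\eta=\theta_\eta(\sigma_j^{-1}g\sigma_j)\,\sigma_j\kappa_\eta=(s_{j*}\eta)(g)^{-1}\,\sigma_j\kappa_\eta. \]
Likewise $G_N$ acts on $\sigma'_k\kappa'_\eta$ by $(s'_{k*}\eta')^{-1}$. Eigenvectors for distinct characters are linearly independent, and $c_1\sigma_1\kappa_\eta \neq 0$. So each $\eta \in \eta_0X^0$ satisfies at least one of the equations
\[ s_{1*}\eta=1, \qquad s_{1*}\eta=s_{j*}\eta \,\,\, (j \neq 1), \qquad s_{1*}\eta=s'_{k*}\phi_*\eta. \]

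Each of these finitely many equations defines a subgroup of $X_K$. These subgroups cover $\eta_0X^0$, so finitely many of their cosets cover $X_K$. By a lemma of B.~H.~Neumann \cite{bhn}, if a group is a finite union of cosets of subgroups then one of the subgroups has finite index. Lemma \ref{gw} rules this out for equations of the first two kinds. So there are an index $k$ and a subgroup $X^1 \subset X_K$ of finite index such that
\begin{equation}\label{match} s_{1*}\eta=s'_{k*}\phi_*\eta \qquad {\rm for\ all\ } \eta \in X^1. \end{equation}

Let $g \in \Gal(N/\Q)$. If $gs'_k=s'_k$, then (\ref{match}) shows that $(gs_1)_*=s_{1*}$ on $X^1$, and so $gs_1=s_1$ by lemma \ref{gw}. The converse holds for the same reason, as $\phi_*X^1$ has finite index in $X_L$. Hence $s_1K=s'_kL$, and $s=(s'_k)^{-1}s_1$ is an isomorphism $K \iso L$. Finally, by (\ref{match}) the homomorphism $\eta \mapsto s_*\eta/\phi_*\eta$ sends $X^1$ into the finite group $\ker s'_{k*}$. Thus $s$ is adapted to $\phi$. \end{proof}

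\subsection{Passing to the limit}

Suppose that $\Omega/K$ and $\Omega'/L$ are Galois extensions of number fields with $\Omega$ and $\Omega'$ totally real and $p$-saturated, and that $\phi:\Gal(\Omega/K) \iso \Gal(\Omega'/L)$. If $E$ is a finite subextension of $\Omega/K$, we will write $E'$ for the fixed field of $\phi(\Gal(\Omega/E))$. We have $E(p) \subset \Omega$, and $\Gamma_E$ is the maximal pro-$p$ quotient of $\Gal(\Omega/E)$. The same holds for $E'$. So $\phi$ gives isomorphisms
\[ \phi_E:\Gamma_E \iso \Gamma_{E'}. \]

\begin{lem}\label{glue} Suppose that, for every sufficiently large finite subextension $E$ of $\Omega/K$, there is an isomorphism $s_E:E \iso E'$ adapted to $\phi_E$. Then $\phi$ is induced by a unique isomorphism $\Omega \iso \Omega'$. \end{lem}

\begin{proof} Let $i:E \into E_1$ be an inclusion of two such fields, and let $i':E' \into E_1'$ be the corresponding inclusion. Then $\phi_{E_1*}i_*=i'_*\phi_{E*}$. Hence $(s_{E_1}i)_*$ and $(i's_E)_*$ agree on a subgroup of finite index in $X_E$, and lemma \ref{gw} shows that $s_{E_1}$ extends $s_E$. So the $s_E$ fit together to give an isomorphism $s:\Omega \iso \Omega'$.

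If $E/K$ is Galois and $g \in \Gal(\Omega/K)$, then $\phi_{E*}g_*=\phi(g)_*\phi_{E*}$ on $X_E$. The same argument gives $s_Eg=\phi(g)s_E$ on $E$. Thus $s$ induces $\phi$. Any isomorphism inducing $\phi$ restricts on each $E$ to an isomorphism adapted to $\phi_E$, and so must equal $s$. \end{proof}

\section{Proofs of the theorems}

\subsection{Pro-$p$ extensions}

In the situation of theorem \ref{thma} or \ref{thmb}, the field $L$ is totally real by lemma \ref{adm}. So by lemma \ref{glue}, with $\Omega=K(p)$ and $\Omega'=L(p)$, it will suffice to verify the hypotheses of lemma \ref{key} for $\phi_E$ whenever $E$ is sufficiently large.

\begin{proof}[Proof of theorem \ref{thma}] Let $\gp$ be a visible $p$-adic place of $K(p)$. By lemma \ref{corr} the place $\gq=\phi(\gp)$ is $p$-adic and $\phi(D_\gp)=D_\gq$. For any $E$ take $B=D_\gp \cap \Gamma_E$, and take $\eta_0 \in X_E$ as in lemma \ref{adm}. The restriction map in lemma \ref{key} is then the identity of a space which is non-zero by lemma \ref{loclem}. \end{proof}

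\begin{proof}[Proof of theorem \ref{thmb}] If $\gp$ is $p$-adic then $D_\gp^{\rm ab}$ has $\Z_p$-rank at least $2$, so $\psi$ is not injective on $D_\gp$. Hence the first condition implies the second.

Conversely suppose that $1 \neq \gamma \in D_\gp \cap \phi^{-1}(D_\gq)$, with $\gp$ and $\gq$ both $p$-adic and with $\psi(\gamma)=1$. By theorem \ref{thma} we may assume that $K(p)$ has no visible $p$-adic place. By lemma \ref{corr} neither has $L(p)$. So the trivial character is admissible for every layer of either extension, and we take $\eta_0=1$.

By part \ref{dec0} of lemma \ref{dec} there is an open subgroup $\Gamma_{E_0}$ containing $\gamma$, which has a character of order $p$ that is non-trivial on $\gamma$. Thus $\gamma$ belongs to a basis of the free pro-$p$ group $D=D_\gp \cap \Gamma_{E_0}$. The values of a $1$-cocycle $D \ra \Z_p(\psi)$ on a basis can be chosen freely, so there is one such cocycle $c$ with $c(\gamma)=1$.

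For $E \supset E_0$ choose $n \geq 1$ with $\gamma^n \in \Gamma_E$, and let $B$ be the subgroup generated by $\gamma^n$. Then $B$ acts trivially on $V_1=R(\psi)$, and $c(\gamma^n)=n \neq 0$. So the class of $c$ in $H^1(D_\gp \cap \Gamma_E,V_1)$ has non-zero restriction to $B$, as required. \end{proof}

\subsection{Larger extensions}

\begin{proof}[Proof of theorem \ref{thmc}] Let $\phi:\Gal(\Omega/K) \iso \Gal(\Omega'/L)$. We will first use the prime $\ell$ to find a place of $\Omega'$ corresponding to $\gp$.

Consider the finite Galois subextensions $E$ of $\Omega/K$ for which $E_\gp$ contains a primitive $\ell^{th}$ root of unity. They exhaust $\Omega$. For each of them $\phi$ gives an isomorphism $\Gal(E(\ell)/E) \iso \Gal(E'(\ell)/E')$. By lemma \ref{corr}, with $\ell$ in place of $p$, it carries the decomposition group of $\gp$ onto that of a unique place $\gq_E$ of $E'(\ell)$.

Suppose that $E \subset E_1$. The decomposition group of $\gp$ in $\Gal(E_1(\ell)/E_1)$ maps onto an open, and hence non-trivial, subgroup of its decomposition group in $\Gal(E(\ell)/E)$. So the decomposition groups of $\gq_E$ and of $\gq_{E_1}|_{E'(\ell)}$ have non-trivial intersection, and these two places coincide by lemma \ref{dec}. Thus the $\gq_E$ define a place $\gq$ of $\Omega'$.

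By lemma \ref{dec} again, an element of $\Gal(\Omega/K)$ fixes $\gp$ if and only if, for every $E$, its conjugation action preserves the decomposition group of $\gp$ in $\Gal(E(\ell)/E)$. The analogous statement holds for $\gq$. Hence $\phi$ carries the stabilizer of $\gp$ onto the stabilizer of $\gq$.

We now return to the prime $p$. For any finite subextension $E$ of $\Omega/K$, we have shown that $\phi_E:\Gamma_E \iso \Gamma_{E'}$ carries $D_\gp$ onto $D_\gq$. Comparing the $\Z_p$-ranks of the abelianizations, we see that $\gq$ is $p$-adic. So lemma \ref{key} applies to $\phi_E$, with $B=D_\gp$ and with $\eta_0$ as in lemma \ref{adm}. The theorem follows from lemma \ref{glue}. \end{proof}

\begin{proof}[Proof of corollary \ref{cord}] The given isomorphism induces one between the maximal pro-$p$ quotients $\Gamma_K$ and $\Gamma_L$, so $L$ is totally real by lemma \ref{adm}. As $2 \notin \Sigma$, the fields $K^\Sigma$ and $L^\Sigma$ are totally real. They are $r$-saturated for every $r \in \Sigma$.

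Let $\gp$ be a $p$-adic place of $K^\Sigma$. By part \ref{gw1} of lemma \ref{gw}, applied with $r$ in place of $p$ to the finite layers, $(K^\Sigma)_\gp$ has no cyclic extension of degree $r$ for any $r \in \Sigma$. However $(K^\Sigma)_\gp(\zeta_\ell)$ is a cyclic extension of $(K^\Sigma)_\gp$ whose degree divides the order of $p$ in $\F_\ell^\times$. It is therefore trivial, and theorem \ref{thmc} applies. \end{proof}

\end{document}
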